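\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\nb}{\bar{n}}
\newcommand{\Sb}{\bar{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\li}{\operatorname{li}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\subjclass{Primary: 37D40; Secondary: 11M36, 37C30, 37C83}
\keywords{Symbolic dynamics, Selberg zeta function, Hecke triangles, cone surfaces}

\begin{document}

\title[The Selberg zeta function of a cone surface]{An asymptotic Riemann hypothesis for the geodesic flow on hyperbolic cone surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Selberg zeta function of a hyperbolic surface of finite area with arbitrary cone angles, such as a Hecke triangle surface with real parameter or the double of a hyperbolic polygon. In general there is no Fuchsian group and the geodesic flow is discontinuous. We prove that the zeta function is nevertheless holomorphic for $\Re s>\frac12$ and has only finitely many zeros in each half-plane $\Re s\ge\frac12+\eps$. The prime geodesic theorem follows with the error term $O(x^{3/4+\eps})$.
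\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Closed geodesics on a hyperbolic surface of finite area are counted by the zeta function which Selberg \cite{Se} introduced in 1956. His trace formula shows that this function has only finitely many zeros to the right of the line $\Re s=\frac12$, and this leads to the prime geodesic theorem with exponent $\frac34$, see \cite{He}.

Symbolic dynamics gives a second approach, in which the zeta function appears as a Fredholm determinant. It goes back to Ruelle \cite{Ru} and, for the modular surface, to Mayer \cite{Ma}. For the Hecke triangle surfaces a suitable cross-section and coding were found by Mayer and Str\"omberg \cite{MS}, and transfer operators were constructed in \cite{MMS} and \cite{MP}. This approach yields the analytic continuation, but for the position of the zeros it relies on the self-adjointness of the Laplacian.

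The Hecke triangle with angles $\frac\pi2,\frac\pi q,0$ exists for every real $q>2$, and the spectral theory of this family has been studied by Judge \cite{Ju} and by Hillairet and Judge \cite{HJ}. If $q$ is not an integer, then two geodesics passing a vertex on opposite sides separate at once, and Selberg's formula does not apply. It is natural to ask whether the line $\Re s=\frac12$ belongs to the group or to the flow. We show that it belongs to the flow.

For smooth flows much is known in this direction. The method of Dolgopyat \cite{Do} and Liverani \cite{Li} gives a zero-free strip of some small width, see Pollicott and Sharp \cite{PS}. For contact Anosov flows Tsujii \cite{Ts} obtained an explicit essential spectral gap, equal to $\frac12$ in curvature $-1$, and Faure and Tsujii \cite{FT} treated zeta functions. For flows with discontinuities, exponential mixing at a small rate was proved by Baladi and Liverani \cite{BL} and by Baladi, Demers and Liverani \cite{BDL}. As explained in \cite{BL}, Tsujii's function spaces cannot be used there, because multiplication by a characteristic function is unbounded on them. We are not aware of an earlier result which reaches the critical line for a billiard or geodesic flow with true discontinuities.

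The paper is arranged as follows. The results are stated below, and Section 2 sets up the flow and a cross-section. In Section 3 we construct a coding with finitely many states and countably many transitions, in the spirit of Young \cite{Yo}. It gives the continuation of the zeta function in Section 4. Section 5 contains the main estimate, which concerns correlations at high frequency. In Section 6 it is carried over to the zeta function. Three lemmas on orbits near the singularities are proved in Section 7.

\subsection{Hyperbolic cone surfaces and their zeta functions}

\begin{defn}
A \emph{hyperbolic cone surface} $\M$ is a connected, oriented, complete surface of finite area and curvature $-1$ with finitely many cone points and finitely many cusps. The cone angles are arbitrary positive numbers. We write $\M^\circ$ for the complement of the cone points. All geodesics are understood to lie in $\M^\circ$.
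\end{defn}

The double of a hyperbolic polygon, possibly with ideal vertices, is such a surface, and its geodesics are the lifts of the billiard trajectories. The double of the triangle with angles $\frac\pi2,\frac\pi q,0$ is the \emph{Hecke surface} $\M_q$. For integers $q\ge3$ these are the surfaces of \cite{MS}.

\begin{defn}
Let $\gamma$ run over the primitive oriented closed geodesics of $\M$, and let $\ell(\gamma)$ be the length. We set
\[
Z(s)=\prod_\gamma\prod_{k\ge0}\bigl(1-e^{-(s+k)\ell(\gamma)}\bigr),\qquad
\pi(x)=\#\{\gamma\mid e^{\ell(\gamma)}\le x\}.
\]
\end{defn}

\begin{thm}\label{thm:RH}
Let $\M$ be a hyperbolic cone surface. The product $Z(s)$ converges for $\Re s>1$ and extends holomorphically to $\Re s>\frac12$. For every $\eps>0$ it has only finitely many zeros with $\Re s\ge\frac12+\eps$. It has a simple zero at $s=1$ and no other zero with $\Re s\ge1$.
\end{thm}

\begin{thm}\label{thm:PGT}
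Let $s_1,\dots,s_m$ be the zeros of $Z$ with $\frac34<\Re s_j<1$, repeated according to multiplicity, and put $\li(x^s)=\int_2^xy^{s-1}(\log y)^{-1}dy$. Then for every $\eps>0$
\[
\pi(x)=\li(x)+\sum_{j=1}^m\li(x^{s_j})+O\bigl(x^{3/4+\eps}\bigr).
\]
\end{thm}

\begin{rem}
The number $\frac12$ cannot be lowered in this class of surfaces, since a closed surface without cone points has infinitely many zeros on $\Re s=\frac12$. Theorem \ref{thm:RH} is an asymptotic form of the Riemann hypothesis. We do not prove that the zeros with $\Re s>\frac12$ are real or finite in number, and we do not continue $Z$ across the critical line. The Laplacian is not used anywhere.
\end{rem}

Constants $C$ and implied constants depend only on $\M$ and the cross-section, unless we indicate otherwise.

\section{The Geodesic Flow on $\M$}

The unit tangent bundle $Y$ of $\M^\circ$ has charts in $G=\mathrm{PSL}_2(\mathbb R)$ whose transition maps are left translations. Hence paths in $Y$ can be \emph{developed} into $G$, and right multiplication by
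\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
n_u=\begin{pmatrix}1&0\\u&1\end{pmatrix},\qquad
\nb_v=\begin{pmatrix}1&v\\0&1\end{pmatrix}
\]
defines the geodesic flow and the unstable and stable horocycle flows. Each of them moves the base point with unit speed, is defined for all times outside a null set, and preserves the Liouville measure. In the coordinates $xn_u\nb_va_t$ this measure is $du\,dv\,dt$. In $G$ we have
\begin{equation}\label{eq:comm}
n_ua_t=a_tn_{ue^t},\qquad \nb_va_t=a_t\nb_{ve^{-t}}.
\end{equation}
Let $d(x)$ be the distance from the base point of $x$ to the cone points. A relation of $G$ may fail on $Y$, but it holds at $x$ if the paths on both sides are shorter than $d(x)$. The first relation in \eqref{eq:comm} also holds at $x$ if no orbit starting on the arc $xn_{[0,u]}$ hits a cone point up to time $t$.

The \emph{flip} $x\mapsto-x$ reverses the geodesic flow and interchanges the two horocycle flows. We fix $r_0\in(0,\frac1{10})$ such that the balls of radius $10r_0$ about the cone points are disjoint embedded cones.

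\begin{lem}\label{lem:erg}
The geodesic flow is ergodic for the Liouville measure.
\end{lem}

The proof is given in Section 7.

\begin{defn}
A \emph{diamond} is a set $\{xn_u\nb_v\mid(u,v)\in D\}$ lying over a small embedded disc in $\M^\circ$. Here $D\subset[-\frac1{100},\frac1{100}]^2$ is a closed convex quadrilateral whose sides have slopes between $\frac12$ and $2$ in absolute value.
\end{defn}

The coordinate $u$ determines the forward endpoint of the developed geodesic, and $\eta=v/(1+uv)$ determines the backward endpoint. We call the level curves of $u$ and $\eta$ \emph{stable} and \emph{unstable leaves}. The edges of a diamond are transversal to both.

\begin{lem}\label{lem:section}
There are a finite disjoint union of diamonds $\Sigma\subset\{d\ge r_0/2\}$, horoball neighbourhoods of the cusps (the \emph{cusp regions}) disjoint from $\Sigma$, and constants $\tau_0>0$, $R\ge10$ with the following properties. Every closed geodesic meets $\Sigma$. Consecutive crossings of $\Sigma$ are at least $\tau_0$ apart. If they are more than $R-2$ apart, then the segment between them, shortened by $R/3$ at both ends, lies in a cusp region at distance at least $1$ from its boundary.
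\end{lem}

\begin{proof}
We follow Bowen \cite{Bo}. Let $K$ be the compact set of vectors with $d\ge r_0$ which lie outside fixed horoball neighbourhoods of the cusps. Cover $K$ by finitely many small flow boxes over squares $\{xn_u\nb_v\}$, and treat the squares in turn. Inside its box, the orbit of a point $y$ of the square meets the diamonds already chosen finitely often. So a small diamond around $y$, moved by the flow for a suitable short time, misses them. Finitely many such diamonds cover the square, and they are disjoint if the times are chosen distinct.

Now every point of $K$ is within time $r_0$ of $\Sigma$, and $\tau_0$ exists by compactness. Apart from its two ends, a segment between crossings avoids $K$. So it is either short or lies in one of the horoball neighbourhoods. Choose the cusp regions deep enough, and then $R$ large.
\end{proof}

The \emph{singular set} consists of the cone points and the edges of the diamonds. We let $d_*(x)$ be the minimum of $d(x)$ and the distance in $Y$ from $x$ to the edges. The next lemma is also proved in Section 7. It holds for the reversed flow as well.

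\begin{lem}\label{lem:complexity}
For every $t\ge1$ there is $\delta(t)>0$ with the following properties.

a) An unstable horocycle arc of length $\delta(t)$ contains at most $Ct^2$ points whose orbits hit a cone point up to time $t$.

b) Let $d(x)\ge r_0/2$. The orbit segments of length $t$ starting within $\delta(t)$ of $x$ fall into at most $Ct^3$ classes, such that the segments of one class pass the cone points on the same sides and cross the same diamonds.
\end{lem}

\section{Symbolic Dynamics}

\subsection{The first return map}

The \emph{symbol} of a segment between consecutive crossings consists of its two diamonds and of its homotopy class in $\M^\circ$, the ends being kept in the corresponding discs. A word in the symbols is \emph{admissible} if it is realized by an orbit segment. Two segments with the same word have lifts to the universal cover of $\M^\circ$ which stay close to each other: together with short arcs joining their ends they bound a geodesic quadrilateral or two triangles. We let $t(b)$ be the infimum of the lengths of the segments with word $b$. It increases when $b$ is extended.

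A word $b$ determines an element $g\in G$ such that a segment of length $t$ with word $b$ from $(u,v)$ to $(u',v')$ satisfies $n_u\nb_va_t=gn_{u'}\nb_{v'}$. If $(\alpha,\beta)$ is the first row of $g$, this means
\begin{equation}\label{eq:return}
u=g_b(u'),\qquad e^{-t}=g_b'(u')=\frac1{(\alpha+\beta u')^2},\qquad
v'=g_b'(u')\,v-\frac{\beta}{\alpha+\beta u'}
\end{equation}
for a M\"obius map $g_b$. The last equation gives $|\beta/(\alpha+\beta u')|\le\frac1{50}$. Hence for admissible $b$ and complex $|z|\le2$
\begin{equation}\label{eq:dist}
\tfrac12e^{-t(b)}\le|g_b'(z)|\le2e^{-t(b)},\qquad |g_b''(z)/g_b'(z)|\le1.
\end{equation}
In particular all segments with word $b$ have length at most $t(b)+1$.

\subsection{Thin words}

\begin{defn}
A time interval along an orbit is \emph{critical of the first kind} if it has the form $[c-\rho,c+\rho]$ and $d_*\le e^{-\rho}$ at time $c$. It is \emph{critical of the second kind} if it is a maximal interval spent in a cusp region. A word is \emph{$\vartheta$-thin} if it is realized by a segment, of length $t$ say, which contains at most $\vartheta t$ critical intervals whose union has measure at least $(1-\vartheta)t$.
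\end{defn}

\begin{lem}\label{lem:count}
The sum $\sum_be^{-\sigma t(b)}$ over all admissible words converges for $\sigma>1$. For every $\sigma_0>\frac12$ there is $\vartheta>0$ such that the sum over the $\vartheta$-thin words converges for $\sigma=\sigma_0$.
\end{lem}

This is proved in Section 7. From now on we fix $\sigma_0\in(\frac12,1)$ and such a $\vartheta$, and we say \emph{thin} for $\vartheta$-thin.

\subsection{The Markov structure}

We fix a large constant $C_0$ and then a large integer $\rho_0$. The places between consecutive symbols of a sequence are called \emph{junctions}.

\begin{defn}
The \emph{window} $W_k(\rho)=W^-W^+$ at a junction $k$ consists of the shortest words $W^-$ ending at $k$ and $W^+$ starting at $k$ with $t(W^\pm)\ge\rho$. It is \emph{safe} if it is realized by a segment on which $d_*>C_0e^{-\rho}$ at all times within $R$ of the crossing at $k$.

Let $\rho_k$ be the least integer $\rho\ge\rho_0$ for which $W_k(\rho)$ is safe. If $\rho_k>\rho_0$, then $W_k(\rho_k)$ is called a \emph{deep} window. If there is no such $\rho$, then $\rho_k=\infty$ and the deep window is the whole sequence.
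\end{defn}

\begin{defn}
A symbol $a$ is \emph{huge} if $t(a)>\rho_0^2$. A \emph{state} is a safe window $w=w^-w^+$ of radius $\rho_0$ without huge symbols. A junction $k$ is a \emph{cut} if $W_k(\rho_0)$ is a state and $k$ is interior to no deep window.

A \emph{link} from $w$ to $w'$ is a sequence $w^-bw'^+$, with $b$ not empty, such that the windows of radius $\rho_0$ at the two ends of $b$ are the states $w$ and $w'$, all junctions of $b$ have $\rho_k<\infty$, and their deep windows are contained in $b$. We write $b:w\to w'$. The link is \emph{primitive} if there is no cut strictly inside $b$.
\end{defn}

By Lemma \ref{lem:count} there are finitely many states. The number $\rho_k$ is determined by the symbols in $W_k(\rho_k)$. Therefore links can be concatenated, and each link splits uniquely, at its cuts, into primitive links.

For each admissible window $w$ of radius $\rho_0$ we choose a segment realizing it. Let $u_w,\eta_w$ be its coordinates at the central junction. By \eqref{eq:return} and \eqref{eq:dist} there are $\theta<1$ and a small $\kappa>0$ such that $|g_a'|\le\theta$ within $3\kappa$ of the final $u$-coordinate of any segment with symbol $a$. Put $I_w=[u_w-\kappa,u_w+\kappa]$.

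\begin{lem}\label{lem:shadow}
a) For a link $b:w\to w'$ we have $g_b(I_{w'})\subset I_w$, and $|g_b'|\le\theta$ on the complex $\kappa$-neighbourhood of $I_{w'}$.

b) A bi-infinite sequence with all $\rho_k<\infty$ is the itinerary of exactly one orbit.

c) There is a neighbourhood of $(\eta_w,u_{w'})$ such that, for each $(\eta,u')$ in it and each link $b:w\to w'$, a segment with word $b$ runs from the leaf $\eta$ to the leaf $u'$.
\end{lem}

\begin{proof}
a) Let $w,w'$ be the windows of radius $\rho_0$ at two consecutive junctions, and let $a$ be the symbol between them. Then $aw'^+$ begins with $w^+$, so $|g_a(u_{w'})-u_w|\le Ce^{-\rho_0}$ by \eqref{eq:dist}. Thus $g_a(I_{w'})\subset I_w$ for large $\rho_0$. Now compose.

b) By a), the first equation in \eqref{eq:return} has a unique solution $(u_k)$ in the intervals just used. The third is then an affine contraction and has a unique bounded solution $(v_k)$. Any orbit with the given itinerary has these coordinates. In any case they define a geodesic in the development of the sequence.

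Compare this geodesic with a segment showing that $W_k(\rho_k)=W^-W^+$ is safe. By \eqref{eq:return} and \eqref{eq:dist}, applied first to $W^+$ and then to $W^-$, their coordinates at $k$ differ by $O(e^{-\rho_k})$. Since $C_0$ is large, the geodesic therefore gives an orbit in $Y$, with the prescribed crossings, for time $R$ before and after $k$.

This covers every symbol with $t(a)\le R-2$. For a longer symbol the two pieces which start at its ends enter the same horoball of the universal cover. They join up there because horoballs are convex.

c) The same argument applies to the geodesic with endpoints $\eta$ and $u'$. Its coordinates at the junctions of $w^-$ and $w'^+$ are bounded, and nothing more was used about the ends of a window.
\end{proof}

\begin{lem}\label{lem:thin}
If $\rho_0$ is large, then $\sum e^{-\sigma_0t(b)}$ converges over the primitive links, and $\sum e^{-\sigma_0\ell(\gamma)}$ converges over the closed geodesics without a cut.
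\end{lem}

\begin{proof}
Only finitely many links consist of one symbol. Realize any other primitive link $b$ by a segment of length $t$. Each interior junction lies in a deep window or has a huge symbol in its window of radius $\rho_0$. Such a symbol belongs to $b$, since it does not occur in the two states.

If $\rho_k>\rho_0$, then $W_k(\rho_k-1)$ is not safe. So there is a critical interval of radius $\rho_k-O(1)$ centred within $R$ of the crossing at $k$. The interior crossing times are therefore covered by intervals of two sorts. Those of the first sort have length at least $\rho_0$ and exceed a critical interval by $O(1)$. Those of the second have length at least $\rho_0^2$ and exceed a critical interval by $O(\rho_0)$.

Keep a subfamily with the same union and multiplicity at most two, and pass to the critical intervals. Add the cusp excursions of all symbols with $t(a)\ge\sqrt{\rho_0}$. Any time within another symbol is at most $\sqrt{\rho_0}+1$ away from an interior crossing. We get $O(t/\sqrt{\rho_0})$ critical intervals which miss a set of measure $O(t/\sqrt{\rho_0})$. Hence $b$ is thin.

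For a closed geodesic of length $\ell$ without a cut, do the same on $\mathbb R/\ell\mathbb Z$, with all radii truncated at $\ell$. If every point is interior to one of the critical intervals, shrink those of the first kind about their centres, all at the same speed, until this first fails. The closed intervals still cover the circle.

In either case some point is interior to none of the intervals, and it lies within $O(\sqrt{\rho_0})$ of a crossing. Read one period from this crossing and trim the intervals at its ends. The word obtained is thin if $\ell$ is large. Now apply Lemma \ref{lem:count}.
\end{proof}

\section{The Transfer Operator}

For $0<r\le\kappa$ let $\Omega_w$ be the complex $r$-neighbourhood of $I_w$, and let $A^2(\Omega_w)$ be its Bergman space. On $\bigoplus_wA^2(\Omega_w)$ we define
\[
(\LL_sf)_{w'}(z)=\sum_w\ \sum_{b:w\to w'\text{ primitive}}g_b'(z)^sf_w(g_b(z)).
\]

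\begin{prop}\label{prop:det}
For $\Re s>\sigma_0$ the operators $\LL_s$ form a holomorphic family of trace class operators, and
\[
Z(s)=Z_0(s)\det(1-\LL_s),
\]
where $\log Z_0$ is holomorphic and bounded. Moreover $\log|Z(s)|\le C_{\sigma_0}(1+|\Im s|)$ in this half-plane.
\end{prop}

\begin{proof}
By Lemma \ref{lem:shadow}, $g_b$ maps $\Omega_{w'}$ into the $\theta r$-neighbourhood of $I_w$. So the term belonging to $b$ has trace norm $O_{r,s}(e^{-t(b)\Re s})$, and the series converges by Lemma \ref{lem:thin}.

By the same Lemma \ref{lem:shadow}, the primitive cycles of primitive links correspond bijectively to the closed geodesics with a cut. The map $g$ of a cycle has multiplier $e^{-\ell}$ at its fixed point, and $f\mapsto(g')^sf\circ g$ has trace $e^{-s\ell}/(1-e^{-\ell})$, cf.\ \cite{Ru,Ma}. Hence for large $\Re s$ the determinant is the part of $Z(s)$ belonging to these geodesics. In particular it does not depend on $r$. The remaining part $Z_0$ converges absolutely by Lemma \ref{lem:thin}.

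For the bound we may assume $\Re s\le2$. As in \cite{GLZ} we take $r=\kappa/(1+|\Im s|)$. Then $|g_b'(z)^s|\le Ce^{-\sigma_0t(b)}$ on $\Omega_{w'}$ by \eqref{eq:dist}. The Bergman kernel of $\Omega_w$ is $O(r^{-2})$ on the diagonal over $g_b(\Omega_{w'})$, and $\Omega_{w'}$ has area $O(r)$. So the term of $b$ has Hilbert--Schmidt norm $O(r^{-1/2}e^{-\sigma_0t(b)})$. The trace of $\LL_s$ is bounded by the formula above. We conclude with
\[
\log|\det(1-\LL_s)|\le|\operatorname{tr}\LL_s|+\tfrac12\|\LL_s\|_{HS}^2.\qedhere
\]
\end{proof}

\section{Correlations at High Frequency}

Let $(\Phi_t\varphi)(x)=\varphi(xa_{-t})$. Discontinuities are harmless for bounded variation along unstable horocycles, which is a condition of order $1$ in $L^1$. They are equally harmless for the dual of bounded variation along stable horocycles, which is a condition of order $-1$ in $L^\infty$. We split $\Phi_t$ into three parts. Two of them gain a factor $e^{-t}$ in one of these two spaces, hence $e^{-t/2}$ in $L^2$. The third gains $e^{-t/2}$ by oscillation. Interpolation was used for piecewise hyperbolic maps by Baladi and Gou\"ezel \cite{BG}. Averaging along horocycles and the scale $|\Im z|^{-1/2}$ are familiar from \cite{Li} and \cite{Ts}.

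\subsection{Norms and averaging operators}

Put
\[
[\varphi]_n=\sup_{u\ne0}\frac1{|u|}\int_Y|\varphi(xn_u)-\varphi(x)|\,dx,
\]
and define $[\varphi]_{\nb}$ and $[\varphi]_a$ in the same way. By subadditivity it suffices to consider $u\to0$. Let $U$ be the derivative along the flow $n$. For small $h>0$ set
\[
\|\varphi\|_+=\|\varphi\|_1+h[\varphi]_n+h^2[\varphi]_a,\qquad
\|\varphi\|_-=\|\varphi\|_1+h[\varphi]_{\nb}+h^2[\varphi]_a .
\]
The dual norms with respect to the $L^2$ pairing are denoted by $\|\cdot\|_\pm^*$. The flip interchanges $+$ and $-$, so each estimate below has a mirror image, which we use freely.

\begin{lem}\label{lem:trace}
Suppose that $F\ge0$ and $\int_0^lF(xn_u)\,du\le m$ for almost all $x$. Then $\int F|\varphi|\le m\,(l^{-1}\|\varphi\|_1+[\varphi]_n)$.
\end{lem}

\begin{proof}
After smoothing along $n$ we may assume $\|U\varphi\|_1\le[\varphi]_n$. By invariance of the measure,
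\[
\int F|\varphi|\le\frac ml\int\sup_{0\le u\le l}|\varphi(xn_u)|\,dx\le\frac ml\bigl(\|\varphi\|_1+l\|U\varphi\|_1\bigr).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:growth}
If $0\le t\le t_1$ and $h$ is small in terms of $t_1$, then
\[
h[\Phi_t\varphi]_n\le C(1+t)^2e^{-t}\bigl(\|\varphi\|_1+h[\varphi]_n\bigr).
\]
\end{lem}

\begin{proof}
Let $|u|\le h$. The measure preserving bijections $x\mapsto xa_tn_{ue^t}a_{-t}$ and $x\mapsto xn_u$ agree unless an orbit from $xn_{[0,u]}$ hits a cone point up to time $t$. They therefore map this exceptional set onto the same set $B$, and
\[
\int|\varphi(xa_tn_{ue^t}a_{-t})-\varphi(x)|\,dx\le|u|[\varphi]_n+2\int_B|\varphi|.
\]
By Lemma \ref{lem:complexity}, $B$ meets an unstable arc of length $h$ in measure at most $C(1+t)^2|u|$. Apply Lemma \ref{lem:trace} and divide by $|u|e^t$.
\end{proof}

Let $\chi:[0,\infty]\to[0,1]$ be smooth, with $\chi=0$ on $[0,10]$ and $\chi=1$ on $[20,\infty]$. Let $\zeta$ be a smooth even probability density supported in $[-1,1]$. For $r\le r_0/20$ put $\chi_r=\chi(d/r)$ and
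\[
S_r\varphi(x)=\chi_r(x)\int\zeta(u)\,(\chi_r\varphi)(xn_{ru})\,du .
\]
Define $\Sb_r$ in the same way with $\nb$, and write $S=S_h$, $\Sb=\Sb_h$. These operators are symmetric and have norm at most $1$ on every $L^p$.

\begin{lem}\label{lem:avg}
a) $r^{-1}\|(1-S_r)\varphi\|_1+[S_r\varphi]_n\le C(\|\varphi\|_1+[\varphi]_n)$.

b) On every $L^p$ we have $\|US_r\|\le C/r$, and $\|\Phi_yS_r-S_r\Phi_y\|\le C|y|/r$ for $|y|\le r$.

c) $S$ and $\Sb$ are bounded for both norms $\|\cdot\|_\pm$, uniformly in $h$.
\end{lem}

\begin{proof}
a) By unfolding about a cone point we see that a horocycle arc of length $r_0$ meets $\{d\le20r\}$ in measure $O(r)$. So Lemma \ref{lem:trace} gives $\int_{d\le20r}|\varphi|\le Cr(\|\varphi\|_1+[\varphi]_n)$. This controls $(1-\chi_r)\varphi$ and $(U\chi_r)\varphi$. The average itself changes $\varphi$ by at most $r[\varphi]_n$ in $L^1$ and does not increase $[\varphi]_n$.

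b) The function $\chi_r$ is $C/r$-Lipschitz along the three flows, and \eqref{eq:comm} holds near its support for the parameters which occur.

c) By b) and the flip it remains to bound $h[\Sb\varphi]_n$. Multiplication by $\chi_h$ is bounded for $\|\cdot\|_+$. If $d(x)\ge9h$ and $|u|,|v|\le h$, then we may use at $x$ the relation
\[
n_u\nb_v=\nb_{v'}a_yn_{u'},\qquad v'=\frac v{1+uv},\quad u'=\frac u{1+uv},\quad y=-2\log(1+uv).
\]
Dropping the factor $a_yn_{u'}$ costs $C|u|([\varphi]_n+h[\varphi]_a)$ in $L^1$. The change of variables from $v$ to $v'$ costs $C|u|h\|\varphi\|_1$.
\end{proof}

\subsection{Splitting of the flow}

Let $|\Re z|\le2$, let $T=\Im z$ be large in absolute value, and take $h=|T|^{-1/2}$. Let $\omega$ be a smooth probability density supported in $[0,1]$, and let $\tau\ge1$. We set
\[
J=\int\omega(t)e^{-zt}\Phi_t\,dt,\qquad Q=\Phi_\tau J,\qquad P=Q^2 .
\]
Then $P=E_1+E_2+AB$, where
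\[
E_1=(1-S)P,\qquad E_2=SP(1-\Sb),\qquad A=SQ,\qquad B=Q\Sb .
\]
Put $E=E_1+E_2$. We call a pair of bounded functions $\varphi,\psi$ \emph{normalized} if $\|\varphi\|_+$, $\|\varphi\|_-^*$, $\|\psi\|_-$ and $\|\psi\|_+^*$ are all at most $1$.

\begin{lem}\label{lem:words}
There is a constant $C_1$ such that the following holds with $\mu=C_1\tau e^{-\tau}$. If $h$ is small in terms of $\tau$ and $\varphi,\psi$ are normalized, then for all $k\ge0$ the four numbers
\[
|\langle E^k\varphi,\psi\rangle|,\qquad\|BE^k\varphi\|_2,\qquad\|(E^kA)^*\psi\|_2,\qquad\|BE^kA\|_{L^2\to L^2}
\]
are at most $C\mu^k$.
\end{lem}

\begin{proof}
For small $y$ the operator $(\Phi_y-1)J$ is an integral of the $\Phi_t$, $-1\le t\le2$, against a weight of total mass $O(|y|h^{-2})$. Together with Lemmas \ref{lem:growth} and \ref{lem:avg} this gives
\[
\|Af\|_++\|B^*f\|_-\le C\|f\|_1,\qquad \|E_2\|_++\|E_1^*\|_-\le C .
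\]
By Lemma \ref{lem:avg}\,a) and Lemma \ref{lem:growth}, for $|t-2\tau|\le3$,
\[
\|(1-S)\Phi_tf\|_1+h[(1-S)\Phi_tf]_n\le C\tau^2e^{-2\tau}\|f\|_+ .
\]
This bounds the first two terms of $\|E_1f\|_+$. It also bounds the third, since $(\Phi_y-1)E_1$ differs from $(1-S)(\Phi_y-1)P$ by $O(|y|/h)$ on $L^1$. The mirror image applies to $E_2^*=(1-\Sb)P^*S$. Hence
\[
\|E_1\|_++\|E_2^*\|_-\le C\tau^2e^{-2\tau}.
\]
So each of the $2^k$ products $W$ in the expansion of $E^k$ satisfies
\[
\|W\|_+\,\|W^*\|_-\le(C\tau^2e^{-2\tau})^k .
\]
Now $|\langle W\varphi,\psi\rangle|$ is bounded by each of the two factors on the left. Also $\|BW\varphi\|_1\le C\|W\|_+$ and, by duality, $\|BW\varphi\|_\infty\le C\|W^*\|_-$. The same holds for $(WA)^*\psi$ with the roles reversed. Finally $BWA$ has norm at most $C\|W\|_+$ on $L^1$ and at most $C\|W^*\|_-$ on $L^\infty$. Take geometric means, in the last case by the Riesz--Thorin theorem.
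\end{proof}

\begin{lem}\label{lem:core}
If $1\le t\le t_1$ and $h$ is small in terms of $t_1$, then
\[
\|\Sb J\Phi_tS\|_{L^2\to L^2}\le Ct^3e^{-t/2}.
\]
\end{lem}

\begin{proof}
Choose $I\ge2$ with $2^I\asymp e^t$ and put $r_i=2^ih$ for $i\ge1$. Write $1=D_0+\dots+D_I$, where
\[
D_0=1-S_{r_1},\qquad D_i=S_{r_i}-S_{r_{i+1}}\quad(0<i<I),\qquad D_I=S_{r_I}.
\]
Let $f=J\Phi_tSg$. By Lemma \ref{lem:growth} we have $h[f]_n\le Ct^2e^{-t}\|g\|_1$. So by Lemma \ref{lem:avg} the maps $g\mapsto D_if$ and, for $i\ge1$, $g\mapsto r_iUD_if$ have norm $O(t^22^ie^{-t})$ on $L^1$. They have norm $O(1)$ on $L^\infty$. Their norms on $L^2$ are therefore at most
\[
K_i=Ct\,2^{i/2}e^{-t/2}.
\]
This settles the term $i=0$.

Let $i\ge1$, $r=r_i$, $\|g\|_2=1$ and $\varphi=D_if$. Then $\varphi$ is supported in $\{d\ge10r\}$, where $\chi_h=1$. Hence
\[
\|\Sb\varphi\|_2^2\le\frac Ch\int_{|v|\le2h}|c(v)|\,dv,\qquad
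c(v)=\int\varphi(x\nb_v)\overline{\varphi(x)}\,dx .
\]
Put $y=\pi h^2/2$, so that $e^{2iTy}=-1$. We have $\Phi_{\pm y}J=e^{\pm iTy}J+O(y)$. By Lemma \ref{lem:avg}\,b) it follows that $\Phi_{\pm y}\varphi=e^{\pm iTy}\varphi+O(h)$ in $L^2$.

For $4h^2/r\le|v|\le2h$ set $u=(e^y-1)/v$ and $u'=-e^{-y}u$. Then $|u|\le r/2$, and the relation
\[
n_{u'}\nb_vn_u=a_y\nb_va_y
\]
holds at every $x$ in the support of $\varphi$. Evaluate $\varphi$ at both resulting expressions and integrate against $\overline{\varphi(x)}$. The left side gives $c(v)+O(|u|K_i^2/r)$, and the right side gives $-c(v)+O(h)$. Since also $|c(v)|\le K_i^2$, we get for all $|v|\le2h$
\[
|c(v)|\le CK_i^2\min\Bigl(1,\frac{h^2}{r|v|}\Bigr)+Ch .
\]
Therefore $\|\Sb\varphi\|_2^2\le Ci2^{-i}K_i^2+Ch\le Ct^3e^{-t}$. Sum over $i$.
\end{proof}

\subsection{The Laplace transform of the correlation function}

\begin{prop}\label{prop:corr}
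For every $\eps>0$ there are $T_0$ and $C_\eps$ with the following property. If $\varphi,\psi$ are bounded and $\|\varphi\|_+$, $\|\psi\|_-$ are finite, then $\int_0^\infty e^{-zt}\langle\Phi_t\varphi,\psi\rangle\,dt$ extends holomorphically to
\[
-\tfrac12+\eps<\Re z<2,\qquad|\Im z|>T_0 .
\]
It is bounded there by $C_\eps(\|\varphi\|_++\|\varphi\|_-^*)(\|\psi\|_-+\|\psi\|_+^*)$, with $h=|\Im z|^{-1/2}$.
\end{prop}

\begin{proof}
Fix $z$ and assume that $\varphi,\psi$ are normalized. We choose first $\tau$, then an integer $N$, and finally $T_0$. For $j\ge1$ we can write $P^j$ as $J$ times an integral of the $\Phi_t$ with $2j\tau\le t\le2j(\tau+1)$, of total mass at most $C^j$. After enlarging $C_1$, Lemma \ref{lem:core} therefore gives
\[
\|BP^jA\|_{L^2\to L^2}\le C_\tau(j+1)^3\mu^j\qquad(0\le j\le N).
\]
Consider the seminorm
\[
p(f)=\sup_{k\ge0}\mu^{-k}\bigl(\|BE^kf\|_2+|\langle E^kf,\psi\rangle|\bigr).
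\]
Clearly $p(Ef)\le\mu p(f)$. By Lemma \ref{lem:words} we have $p(\varphi)\le C$ and $p(Ag)\le C\|g\|_2$. Expand $P^N$ and single out the first and the last factor $AB$:
\[
P^N=E^N+\sum_{i+k=N-1}E^iABE^k+\sum_{i+j+k=N-2}E^iA\,(BP^jA)\,BE^k .
\]
This gives $p(P^Nf)\le C_\tau N^5\mu^Np(f)\le(2\mu)^Np(f)$ if $N$ is large. Since also $p(Pf)\le Cp(f)$, we obtain
\[
|\langle P^n\varphi,\psi\rangle|\le C_{\tau,N}(2\mu)^n\qquad\text{for all }n\ge0 .
\]
We take $\tau$ so large that $2\mu e^{(1-2\eps)\tau}\le\frac12$.

We have $e^{-2z\tau}P=\int\omega_2(t)e^{-zt}\Phi_t\,dt$ for a probability density $\omega_2$ supported in $[2\tau,2\tau+2]$. Put $V_z=\int_0^\infty\bigl(\int_t^\infty\omega_2\bigr)e^{-zt}\Phi_t\,dt$. For $\Re z>0$,
\[
\int_0^\infty e^{-zt}\Phi_t\,dt=\sum_{n\ge0}(e^{-2z\tau}P)^nV_z .
\]
By Lemma \ref{lem:growth}, $V_z$ has norm $O_\tau(1)$ for $\|\cdot\|_+$ and for $\|\cdot\|_-^*$. So the functions $\langle(e^{-2z\tau}P)^nV_z\varphi,\psi\rangle$, which are entire in $z$, are $O_\eps(2^{-n})$ in the stated region.
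\end{proof}

\section{The Zeros and the Prime Geodesic Theorem}

\subsection{Segments between two arcs}

Take $\eps=\sigma_0-\frac12$ in Proposition \ref{prop:corr}. Let $\mathcal U$ be a bounded open rectangle in $\{\sigma_0<\Re s<3,\ |\Im s|>T_0\}$ which meets $\Re s>1$.

Let $H$ be an arc of an unstable leaf $\eta_0$ and $V$ an arc of a stable leaf $u_0'$, each inside a diamond. For a word $b$ the pairs $(\eta,u')$ which are joined by a segment with word $b$ form a set whose boundary lies on finitely many curves. We say that $H$ and $V$ are in \emph{general position} if $(\eta_0,u_0')$ lies on none of these curves and no segment between the two leaves starts at an endpoint of $H$ or ends at an endpoint of $V$. The empty word and segments of length $0$ are included.

\begin{lem}\label{lem:arcs}
Let $H,V$ be in general position and $F\in C^1(H)$. Then the sum $\sum F(u)e^{-s\ell}$ over the segments from $H$ to $V$, where $u$ is the starting point and $\ell$ the length, extends holomorphically to $\mathcal U$. It is bounded there by $C_{\mathcal U}\|F\|_{C^1}$.
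\end{lem}

\begin{proof}
For small $\delta>0$ define on the two diamonds
\[
\varphi^0=1_H(u)F(u)\,\frac1\delta\zeta\Bigl(\frac{\eta-\eta_0}\delta\Bigr)\frac{\partial\eta}{\partial v},\qquad
\psi^0=1_V(v')\,\frac1\delta\zeta\Bigl(\frac{u'-u_0'}\delta\Bigr).
\]
Put $\varphi(xa_{-t})=\varphi^0(x)\omega_0(t)$ and $\psi(xa_t)=\psi^0(x)\omega_0(t)$. Here $\omega_0$ is a smooth probability density on an interval $[0,t_0]$. We take $t_0<\frac14\min(\tau_0,r_0)$ so small that $c(s)=\int\omega_0(t)e^{(1-s)t}dt$ is bounded away from $0$ on $\mathcal U$.

The flow $n$ preserves $\eta$ and the flow $\nb$ preserves $u'$. Hence $\|\varphi\|_+\le C_{\mathcal U}\|F\|_{C^1}$ and $\|\psi\|_-\le C_{\mathcal U}$, uniformly in $\delta$. The integral of $|\varphi|$ over a short stable arc, and that of $\psi$ over a short unstable arc, obey the same bounds. By Lemma \ref{lem:trace} so do $\|\varphi\|_-^*$ and $\|\psi\|_+^*$. For $\Re s>1$ we have
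\[
\int_0^\infty e^{(1-s)t}\langle\Phi_t\varphi,\psi\rangle\,dt
=c(s)^2\sum_b\int\varphi^0(u,v)\,\psi^0(u',v')\,e^{(1-s)\ell}\,du\,dv,
\]
where the integral runs over the segments with word $b$. Now $du=e^{-\ell}du'$. By general position and Lemma \ref{lem:count}, the right side tends to $c(s)^2\sum F(u)e^{-s\ell}$ as $\delta\to0$. Apply Proposition \ref{prop:corr} and Vitali's theorem.
\end{proof}

\subsection{Zeros with large imaginary part}

\begin{prop}\label{prop:free}
$\det(1-\LL_s)\ne0$ for $\Re s>\sigma_0$ and $|\Im s|>T_0$.
\end{prop}

\begin{proof}
Suppose there is a zero in some rectangle $\mathcal U$. Then $(1-\LL_s)^{-1}$ has a pole there. So there are states $w,w'$ and $f\in A^2(\Omega_w)$ such that
\begin{equation}\label{eq:links}
\sum_{b:w\to w'}g_b'(u')^sf(g_b(u')),
\end{equation}
summed over \emph{all} links, continues to a function with a pole in $\mathcal U$ for all but finitely many $u'\in I_{w'}$.

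Choose such a $u'$, and $\eta$, as in Lemma \ref{lem:shadow}\,c). We can also arrange that $(\eta,u')$ avoids the countably many curves on which the geodesic with these endpoints, in the development of some path, meets a cone point or an edge. Let $\mathcal B$ be the set of words of segments from the leaf $\eta$ to the leaf $u'$ which begin with $w^+$ and end with $w'^-$. Apart from finitely many short words, which we ignore, every link $w\to w'$ belongs to $\mathcal B$.

Let $b\in\mathcal B$, and take windows in $w^-bw'^+$. Call a junction $k$ of $b$ \emph{left-bad} if the windows $W_k(\rho)$ with $\rho=\rho_0$ or $\rho_0<\rho\le t(b_{<k})$ all end inside $b$ and none of them is safe. Here $b_{<k}$ is the part of $b$ before $k$. Define \emph{right-bad} symmetrically. By considering the shorter side of each junction we see that $b$ is a link if and only if it has no bad junction of either kind.

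A left-bad junction is recognized from a prefix of $b$. Let $\mathcal P$ be the set of minimal prefixes, of words in $\mathcal B$, which exhibit one. Let $\mathcal Q$ be the corresponding set of suffixes. The indicator function of the links in $\mathcal B$ is
\begin{equation}\label{eq:incl}
\Bigl(1_{b\text{ begins with }w^+}-\sum_{p\in\mathcal P}1_{b\text{ begins with }p}\Bigr)
\Bigl(1_{b\text{ ends with }w'^-}-\sum_{q\in\mathcal Q}1_{b\text{ ends with }q}\Bigr).
\end{equation}

A left-bad junction at a large time $c$ gives a critical interval which differs from $[0,2c]$ by $O(1)$. So each $p\in\mathcal P$ is covered, up to a bounded amount of time, by this interval and the cusp excursion of its last symbol, if there is one. Hence all but finitely many words of $\mathcal P$ are thin, and likewise for $\mathcal Q$.

Insert \eqref{eq:incl} into \eqref{eq:links} and multiply out. Each $b$ occurs in at most four terms. If the prefix and the suffix overlap, then $b$ is thin or belongs to a finite set. So these terms converge absolutely on $\mathcal U$.

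In the other terms $b=pb'q$ with $p\in\mathcal P\cup\{w^+\}$ and $q\in\mathcal Q\cup\{w'^-\}$. The points reached from the leaf $\eta$ along the word $p$ lie on one unstable leaf. They form $O(t(p))$ arcs $H$, since each symbol restricts $u$ to a bounded number of intervals. In the same way the points from which $q$ leads to the leaf $u'$ form $O(t(q))$ arcs $V$ of a stable leaf. These arcs are in general position.

For fixed $p$ and $q$ the sum over $b'$ is therefore $g_q'(u')^s$ times $O(t(p)t(q))$ sums as in Lemma \ref{lem:arcs}, with $F=(g_p')^s\,f\circ g_p$. By \eqref{eq:dist} it is holomorphic on $\mathcal U$ and at most
\[
C_{\mathcal U,f}\;t(p)\,t(q)\,e^{-(t(p)+t(q))\Re s}.
\]
By Lemma \ref{lem:count} this is summable over $p$ and $q$, locally uniformly on $\mathcal U$. So \eqref{eq:links} has no pole in $\mathcal U$, a contradiction.
\end{proof}

\subsection{The leading zero}

\begin{lem}\label{lem:one}
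$Z$ has a simple zero at $s=1$ and no other zero with $\Re s\ge1$.
\end{lem}

\begin{proof}
For $\Re s>1$ the product converges by Lemma \ref{lem:count}.

On an unstable leaf, the points whose itinerary begins with $b$ have length $O(e^{-t(b)})$. By Lemma \ref{lem:count} and the Borel--Cantelli lemma, almost every point of the leaf has only finitely many thin prefixes. Only countably many points meet the singular set or escape into a cusp in forward time. For any other point with finitely many thin prefixes, only finitely many deep windows reach back to time $0$, since each of them, from some point on, gives a thin prefix as in the last proof. The same holds on stable leaves in backward time.

An orbit with these properties in both directions has infinitely many cuts in both directions. Otherwise the argument of Lemma \ref{lem:thin} would show that the long words ending at the end of a chain of deep windows and huge symbols are thin. In particular the graph of states and primitive links contains a cycle.

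Let $w$ be a state on a cycle. The corresponding closed geodesic stays away from the singular set, so the points of a short unstable arc through it share its past itinerary. By the same reasoning almost all of them have cuts with state $w$ in the remote past and infinitely many cuts in the future. Thus the set $\Lambda_w^+\subset I_w$ of coordinates of infinite chains of links starting at $w$ has positive length. So has the set $\Lambda_w^-$ of $\eta$-coordinates of infinite chains ending at $w$.

By Lemma \ref{lem:shadow}\,b) every point of $\Lambda_w^-\times\Lambda_w^+$ lies on an orbit with a cut of state $w$. These orbits have positive measure. By Lemma \ref{lem:erg}, any two states lying on cycles are therefore joined by a link. We discard the other states, which does not change the determinant.

Now we use the Ruelle--Perron--Frobenius theorem for a strongly connected system of contractions with finitely many vertices and summable weights, see \cite{MU} and \cite[Ch.~4]{PP}. It says that for real $s>\sigma_0$ the spectral radius $\lambda(s)$ of $\LL_s$ is a simple eigenvalue with $\lambda'(s)<0$. It also says that, if $\lambda(1)=1$ and $1$ is an eigenvalue of $\LL_{1+iT}$, then $e^{iT\ell}=1$ for the length $\ell$ of every cycle.

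The intervals $g_b(I_{w'})$, with $b$ a chain of $n$ primitive links, cover $\Lambda_w^+$. Hence $\lambda(1)\ge1$, and equality holds because there is no zero with $s>1$. So $s=1$ is a simple zero. A zero at $1+iT$ with $T\ne0$ would make the determinant periodic with period $iT$, contrary to Proposition \ref{prop:free}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RH}]
Combine Propositions \ref{prop:det} and \ref{prop:free} with Lemma \ref{lem:one}, and recall that $\sigma_0\in(\frac12,1)$ was arbitrary.
\end{proof}

\subsection{Counting closed geodesics}

\begin{proof}[Proof of Theorem \ref{thm:PGT}]
By Propositions \ref{prop:det} and \ref{prop:free} and the Borel--Carath\'eodory theorem, $Z'/Z(s)=O_\eps(|\Im s|)$ for $\Re s\ge\frac12+\eps$ and large $|\Im s|$. We may assume that there is no zero on $\Re s=\frac12+\eps$. We have
\[
\sum_\gamma\sum_{k\ge1}\ell(\gamma)e^{-sk\ell(\gamma)}=\frac{Z'}Z(s)-\frac{Z'}Z(s+1).
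\]
Let $F_\delta$ be a smooth decreasing function, equal to $1$ on $[0,1]$ and to $0$ on $[1+\delta,\infty)$, with $F_\delta^{(j)}=O_j(\delta^{-j})$. Its Mellin transform is $O(|s|^{-1}(1+\delta|s|)^{-2})$ in our strip, and it equals $s^{-1}+O(\delta)$ at each zero. Shifting the contour to $\Re s=\frac12+\eps$ gives
\[
\sum_{\gamma,k}\ell(\gamma)F_\delta\bigl(e^{k\ell(\gamma)}/x\bigr)
=x+\sum_{j=1}^m\frac{x^{s_j}}{s_j}+O_\eps\bigl(x^{3/4}+\delta x+\delta^{-1}x^{1/2+\eps}\bigr).
\]
The sum of $\ell(\gamma)$ over $e^{k\ell(\gamma)}\le x$ lies between the values of the left side at $x/(1+\delta)$ and at $x$. Take $\delta=x^{-1/4}$. The terms with $k\ge2$ contribute $O(x^{1/2+\eps})$, and the theorem follows by partial summation.
\end{proof}

\section{Lemmas on Orbits near the Singular Set}

\begin{proof}[Proof of Lemma \ref{lem:complexity}]
There is nothing to prove at distance more than $t+1$ from $\Sigma$ and the cone points. So on $\{d\ge r_0/2\}$ it suffices, by compactness, to treat a neighbourhood of a fixed $x$.

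Follow the geodesic of $x$. Whenever it hits a cone point, continue it in two ways, making an angle $\pi$ on the left or on the right. This gives finitely many paths of length $t$. Each contains $O(t)$ cone points, and all develop onto the same line. An orbit starting close enough to $x$ follows one of these paths, and its choice at a cone point is the side of the line on which it runs. It crosses the line at most once. Hence only $O(t)$ paths are followed.

Each cone point on such a path lies on at most one geodesic of a given unstable arc. This proves a) near $x$. Each path meets $O(t)$ diamonds. Whether a nearby geodesic meets one of them is decided by the signs of four polynomials of bounded degree in its two endpoints, and $O(t)$ such polynomials have $O(t^2)$ sign patterns. A crossing at the very beginning or end adds a bounded factor. This proves b).

It remains to prove a) for a short arc within $r_0$ of a cone point. Unfolding about this point shows that at most one of its orbits hits the point before time $3r_0$. At that time the two remaining arcs lie in $\{d\ge r_0\}$, where a) is known.
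\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
Fix a large $t_1$ with $e^{t_1}\in\mathbb N$, and let $\delta$ be small in terms of $t_1$. For $m\ge0$ cut the diamonds along nested grids of rectangles of size $\delta e^{-mt_1}\times\delta$ in the coordinates $(u,v)$. By \eqref{eq:comm}, the developments of orbits starting in one rectangle stay $O(\delta)$-close up to time $mt_1$. A \emph{cell of level $m$} is a class of such orbits which, up to this time, pass the cone points on the same sides and cross the same diamonds.

Apply Lemma \ref{lem:complexity}\,b), starting at most one unit of time before $mt_1$, at a moment when $d\ge r_0/2$. It shows that a cell of level $m$ splits into at most $Ct_1^3e^{t_1}$ cells of level $m+1$. The factor $e^{t_1}$ is the number of subrectangles. A cell of level $\lceil(t+2)/t_1\rceil$ accounts for $O(t_1)$ words with $t\le t(b)\le t+1$. Since $t_1$ is arbitrary, the first claim follows.

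Now consider the thin words realized by segments of length $t+O(1)$. Fix the kinds of the critical intervals, and their endpoints up to an error $1$. There are at most $Ce^{C\vartheta\log(1/\vartheta)t}$ choices. Let $F$ be the union of the right halves of the intervals of the first kind and the left halves of those of the second kind. The union of the other halves plays the same role for the reversed flow, to which the argument applies equally. So we may assume $|F|\ge(1-\vartheta)t/2$.

Let $[c-\rho,c+\rho]$ be of the first kind, with $\rho\ge t_1$. Note that $c\ge\rho$. Once the level exceeds $(c+1)/t_1$, the cell determines, up to $O(1)$ choices, the developed cone point or edge near which the orbit passes at time $c$. At this time a change of $v$ moves the orbit by $O(e^{-c})=O(e^{-\rho})$, while a change of $u$ is magnified by $e^c$ in the unstable direction. The geodesics through a point, or through an edge, form a curve transversal to both the stable and the unstable direction. Hence $u$ is confined to $O(1)$ intervals of length $O(e^{-c-\rho})$.

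For an interval of the second kind the cell determines in the same way the horoball which is entered at time $c-\rho$. An orbit which stays in it for time $2\rho$ enters at an angle $O(e^{-\rho})$ with the vertical. Hence $u$ is confined to $O(1)$ intervals of length $O(e^{-c})$.

In both cases the factor $e^{t_1}$ can be replaced by $O(1)$ in all steps contained in the relevant half, apart from a bounded number. So for each choice the number of words is at most
\[
C_{t_1}(Ct_1^3)^{t/t_1}\exp\bigl(t-|F|+Ct_1\vartheta t\bigr).
\]
Choose first $t_1$ large and then $\vartheta$ small. The total is then $O(e^{\sigma_1t})$ with $\sigma_1<\sigma_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:erg}]
Let $f$ be the Birkhoff average of a function $\varphi\in C_c^\infty(Y)$. We must show that $f$ is constant. Iterating Lemma \ref{lem:growth} with a fixed large $t$ gives $\sup_{t\ge0}[\Phi_t\varphi]_n<\infty$. Hence $[f]_n<\infty$, and by the flip $[f]_{\nb}<\infty$. So the distributional derivatives $Uf$ and $\bar Uf$ along the two horocycle flows are finite measures. Since $f$ is invariant, it is locally of bounded variation on $Y$.

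Let $Y^-$ and $Y^+$ be the sets of points whose backward, respectively forward, orbit hits a cone point. The time $t$ map is a diffeomorphism on its open domain of definition. So for Borel sets $D\subset Y\setminus Y^-$ the relation \eqref{eq:comm} gives
\[
|Uf|(D)=e^{-t}|Uf|(Da_{-t})\longrightarrow0\qquad(t\to\infty).
\]
Thus $Uf$ is carried by $Y^-$, and likewise $\bar Uf$ is carried by $Y^+$.

The set $Y^-$ is a countable union of smooth surfaces, swept out by the rays leaving the cone points. The corresponding Jacobi field is $\sinh t$, so these surfaces are transversal to both horocycle flows. On a smooth surface the derivative of a function of bounded variation equals the jump times the normal times the area measure \cite[Thm.~3.77]{AFP}.

The set $Y^-\cap Y^+$ consists of countably many orbits and has no area. Since $\bar Uf$ vanishes on $Y^-\setminus Y^+$, the jump vanishes almost everywhere on $Y^-$. Hence $Uf=0$, and in the same way $\bar Uf=0$. As $Y$ is connected, $f$ is constant.
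\end{proof}

\begin{thebibliography}{99}
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem{BDL} V. Baladi, M. Demers and C. Liverani, Exponential decay of correlations for finite horizon Sinai billiard flows, \emph{Invent. Math.} 211 (2018), 39--177.
\bibitem{BG} V. Baladi and S. Gou\"ezel, Good Banach spaces for piecewise hyperbolic maps via interpolation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).
\bibitem{BL} V. Baladi and C. Liverani, Exponential decay of correlations for piecewise cone hyperbolic contact flows, \emph{Comm. Math. Phys.} 314 (2012).
\bibitem{Bo} R. Bowen, Symbolic dynamics for hyperbolic flows, \emph{Amer. J. Math.} 95 (1973).
\bibitem{Do} D. Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} 147 (1998).
\bibitem{FT} F. Faure and M. Tsujii, The semiclassical zeta function for geodesic flows on negatively curved manifolds, \emph{Invent. Math.} 208 (2017).
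\bibitem{GLZ} L. Guillop\'e, K. Lin and M. Zworski, The Selberg zeta function for convex co-compact Schottky groups, \emph{Comm. Math. Phys.} 245 (2004).
\bibitem{He} D. Hejhal, \emph{The Selberg trace formula for $\mathrm{PSL}(2,\mathbb R)$}, Lecture Notes in Math. 548 and 1001, Springer, 1976 and 1983.
\bibitem{HJ} L. Hillairet and C. Judge, Hyperbolic triangles without embedded eigenvalues, \emph{Ann. of Math.} 187 (2018).
\bibitem{Ju} C. Judge, On the existence of Maass cusp forms on hyperbolic surfaces with cone points, \emph{J. Amer. Math. Soc.} 8 (1995).
\bibitem{Li} C. Liverani, On contact Anosov flows, \emph{Ann. of Math.} 159 (2004).
\bibitem{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph directed Markov systems}, Cambridge University Press, 2003.
\bibitem{Ma} D. Mayer, The thermodynamic formalism approach to Selberg's zeta function for $\mathrm{PSL}(2,\mathbb Z)$, \emph{Bull. Amer. Math. Soc.} 25 (1991).
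\bibitem{MMS} D. Mayer, T. M\"uhlenbruch and F. Str\"omberg, The transfer operator for the Hecke triangle groups, \emph{Discrete Contin. Dyn. Syst.} 32 (2012).
\bibitem{MS} D. Mayer and F. Str\"omberg, Symbolic dynamics for the geodesic flow on Hecke surfaces, \emph{J. Mod. Dyn.} 2 (2008).
\bibitem{MP} M. M\"oller and A. Pohl, Period functions for Hecke triangle groups, and the Selberg zeta function as a Fredholm determinant, \emph{Ergodic Theory Dynam. Systems} 33 (2013).
\bibitem{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).
\bibitem{PS} M. Pollicott and R. Sharp, Exponential error terms for growth functions on negatively curved surfaces, \emph{Amer. J. Math.} 120 (1998).
\bibitem{Ru} D. Ruelle, Zeta-functions for expanding maps and Anosov flows, \emph{Invent. Math.} 34 (1976).
\bibitem{Se} A. Selberg, Harmonic analysis and discontinuous groups in weakly symmetric Riemannian spaces with applications to Dirichlet series, \emph{J. Indian Math. Soc.} 20 (1956).
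\bibitem{Ts} M. Tsujii, Quasi-compactness of transfer operators for contact Anosov flows, \emph{Nonlinearity} 23 (2010).
\bibitem{Yo} L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, \emph{Ann. of Math.} 147 (1998).
\end{thebibliography}

\end{document}
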